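\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\br}{\mathbf R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wf}{\operatorname{WF}}
\newcommand{\subr}{\operatorname{Sub}_r(\Psi)}
\newcommand{\st}{\Sigma_2}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle#1\rangle}
\newcommand{\dl}{\langle\delta\rangle}
\newcommand{\wick}{\mathrm{Wick}}
\newcommand{\bD}{\mathbf D}
\newcommand{\ba}{\mathbf a}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title[Solvability with a loss of $9/4$ derivatives]{Solvability of Operators of Subprincipal Type\\ with a Loss of $9/4$ Derivatives}
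\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dencker has stated that operators of real subprincipal type satisfying condition $\subr$ are microlocally solvable with a loss of $5/2$ derivatives. We lower the loss to $9/4$, under a condition on the antisymmetric part which holds for all operators in Dencker's normal form. The loss is $2$, which is optimal, where the imaginary part of the subprincipal symbol has at most a simple zero on the double characteristics. The added condition cannot be omitted: we give a differential operator which satisfies $\subr$ and is not solvable. For operators of principal type, the proof shows that condition $(\Psi)$ gives solvability with a loss of $5/4$ derivatives, improving Lerner's bound $3/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $P\in\Psi^m_{cl}(\br^n)$ be a properly supported classical pseudodifferential operator. We ask how many derivatives are lost in solving $Pu=g$ near a point where the principal symbol is real and has involutive double characteristics. We use the Weyl quantization and write the symbol of $P$ as $p+p_s+p_{m-2}+\dots$, so that $p$ is the principal and $p_s$ the subprincipal symbol. The $L^2$ Sobolev norms are denoted by $\mn u_{(s)}$.

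\begin{defn}
The operator $P$ is \emph{microlocally solvable} at $w_0\in T^*\br^n\setminus0$ if, for some $N$ and every $g\in H^{loc}_{(N)}$, there is a distribution $u$ with $w_0\notin\wf(Pu-g)$. It is solvable at $w_0$ \emph{with a loss of $k$ derivatives} if for every $s$ there are a neighborhood $\mathcal U$ of the base point and a pseudodifferential operator $Q$ with $w_0\notin\wf(Q)$ such that
\begin{equation}\label{loss}
\mn u_{(s)}\le C\big(\mn{P^*u}_{(s-m+k)}+\mn u_{(s-1)}+\mn{Qu}\big),\qquad u\in C_0^\infty(\mathcal U).
\end{equation}
\end{defn}

By duality, \eqref{loss} gives microlocal solutions $u\in H_{(m-k-s)}$ for $g\in H_{(-s)}$. Both notions are invariant under elliptic factors and under conjugation with elliptic Fourier integral operators, see \cite[Section 26.4]{Ho}.

For operators of principal type, solvability is equivalent to condition $(\Psi)$, which forbids sign changes of $\im ap$ from $-$ to $+$ along the oriented null bicharacteristics of $\re ap$, $a\neq0$. Dencker \cite{De06} proved the sufficiency with a loss of $2$ derivatives, and later with $3/2+\varepsilon$. Lerner \cite{Le06} obtained $3/2$, see also \cite{DeX}, and this is the best bound we know of. Lerner \cite{Le94} also showed that the loss can exceed $1$.

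At involutive double characteristics the subprincipal symbol matters. Necessary conditions on the sign changes of $\im p_s$ were found by Mendoza and Uhlmann \cite{MU1} and by Dencker \cite{DeL,De17,De18}. Sufficient conditions were given in \cite{MU2} when $p$ is a product and $\im p_s\ne0$, and in \cite{De24}, which is our starting point. We recall its hypothesis, in the form in which it is characterized and used there.

\begin{defn}\label{subdef}
An operator of order $2$ satisfies \emph{condition $\subr$} near $w_0$ if the following hold near $w_0$.
\begin{enumerate}
\item The symbol $p$ is real and vanishes of second order on a nonradial involutive manifold $\st\ni w_0$ of codimension $d\ge1$, and its Hessian is nondegenerate on the normal bundle.
\item The function $\re p_s$ is constant on the leaves of $\st$, and its Hamilton field on the symplectic manifold of leaves is nonzero and nonradial.
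\item Let $q=\im p_s|_{\st}$. We never have $q(w)<0<q(w')$ when the leaf of $w'$ equals the leaf of $w$ or comes after it on an integral curve of this field.
\end{enumerate}
\end{defn}

Operators of other orders are first reduced to order $2$ by elliptic factors. The main theorem of \cite{De24} states that $\subr$ implies solvability with a loss of $5/2$ derivatives. In this generality the statement is not correct.

\begin{thm}\label{counter}
Let $\theta(s)=\exp(-\log^2s)$ for $s>0$ and $\theta(s)=0$ for $s\le0$. Define $0\le V\in C^\infty(\br^2)$ by $V(x)=\theta\big(e^{-1/|x|}\sin(1/|x|)\big)$. The operator
\begin{equation}\label{ex}
P=D_t+D_{x_1}^2+D_{x_2}^2+iV(x)D_y+it(x_1D_{x_2}-x_2D_{x_1})
\end{equation}
on $\br^4$ satisfies $\subr$ near the point $w_0$ over the origin where $(\xi,\tau,\eta)=(0,0,1)$, but it is not microlocally solvable at $w_0$.
\end{thm}

The estimates of \cite{De24} are made for a normal form in which $\im p_0=0$ and $|d\im p_s|\le C|dq|$ on $\st$. Here $d\im p_s$ is the full differential, and $dq$ is the differential along $\st$. This normal form cannot always be attained. The Hessian of $p$ turns the normal derivative of $\im p_s$ into a one-form on each leaf, and conjugations change this form only by exact forms. For \eqref{ex} it is a multiple of $t(x_1dx_2-x_2dx_1)$, which is not closed.

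Thus some further hypothesis is needed. Ours is weaker than the existence of the normal form, namely that
\begin{equation}\label{H}
|d\im p_s|^4+|\im p_0|^4\le C\big(|q|+|dq|^2\big)
\end{equation}
at the points of $\st$ on the cosphere bundle near $w_0$. Note that $\im p_s$ and $\im p_0$ are the principal and subprincipal symbols of $(P-P^*)/2i$. Our main result is the following.

\begin{thm}\label{main}
Let $P\in\Psi^m_{cl}$. Assume that $E_1PE_2\in\Psi^2_{cl}$ satisfies $\subr$ near $w_0$ for some elliptic $E_1$ and $E_2$, and let $q$, $p_s$, $p_0$ refer to this product.
\begin{enumerate}
\item[(a)] If \eqref{H} holds, then $P$ is solvable at $w_0$ with a loss of $9/4$ derivatives.
\item[(b)] If $q(w_0)\ne0$ or $dq(w_0)\ne0$, then \eqref{H} is automatic, and $P$ is solvable at $w_0$ with a loss of $2$ derivatives.
\end{enumerate}
\end{thm}

Part (b) is optimal, as one sees by applying $D_t+D_x^2\pm iD_{y_1}$ to $\phi e^{i\lambda y_2}$ with $\phi\in C_0^\infty$. The case $d=0$ of the proof gives a new bound for principal type.

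\begin{thm}\label{pt}
If $P\in\Psi^m_{cl}$ is of principal type and satisfies $(\Psi)$ near $w_0$, then $P$ is solvable at $w_0$ with a loss of $5/4$ derivatives. If this hypothesis holds at all characteristic points over $x_0$, and $\partial_\xi p\ne0$ at these points, then \eqref{loss} holds near $x_0$ with $k=5/4$ and $Q=0$.
\end{thm}

We do not determine the optimal loss in Theorem~\ref{main}(a), which lies between $2$ and $9/4$, or in Theorem~\ref{pt}. Nor do we know whether the term $\im p_0$ is needed in \eqref{H}, or whether \eqref{H} is needed when $d=1$.

The proof uses the method of Dencker and Lerner. The signed distance $\delta$, the weight of Section~\ref{weight} and the Wick multiplier are adapted from \cite{De06,DeX,Le06}, and the multiplier that is linear in $\xi$ comes from \cite{De24}. At frequency $h^{-1}$, the multiplier $M$ of those papers has size $\delta$, and the gain is $h^{1/2}(\mn{Mu}^2+\mn u^2)$. We use a bounded function of $\delta$ instead, and deform it in time so that the gain becomes $\mn{Mu}^2+h^{1/2}\mn u^2$. This replaces the loss $h^{-1/2}$ by $h^{-1/4}$. The deformation is not monotone at the level of symbols. Its positivity, and that of the main term, comes from an approximate factorization of Wick operators, Lemma~\ref{Jlem}.

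Sections~\ref{prep} and~\ref{micro} reduce Theorems~\ref{main} and~\ref{pt} to a semiclassical estimate, which is proved in Sections~\ref{weight}--\ref{mult}. Theorem~\ref{counter} is proved in the appendix. We quote only standard microlocal analysis from \cite{Ho}.

\section{The preparation}\label{prep}

We use coordinates $(x,z;\xi,\zeta)$ with $x\in\br^d$, $z=(t,y)$ and $\zeta=(\tau,\eta)$. Put $D_j=D_{x_j}$ for $1\le j\le d$, $D_0=1$, and $\bD u=(D_0u,\dots,D_du)$. Sums over $j,k$ run from $0$ to $d$.

\begin{prop}
Assume that $P\in\Psi^2_{cl}$ satisfies $\subr$ and \eqref{H}. After conjugation with a Fourier integral operator we have $w_0=(0,0;0,\zeta_0)$ and, microlocally near $w_0$,
\begin{equation}\label{nf}
P^*=D_t+\sum D_ja_{jk}^wD_k+if^w+\sum c_k^wD_k+\sum D_jr_{jk}^wD_k.
\end{equation}
Here $a_{jk}=a_{kj}\in S^0$ are real, $\ba=(a_{jk})_{j,k\ge1}$ is homogeneous and invertible, and $r_{jk}\in S^{-1}$. The symbols $f$ and $c_k$ are independent of $\xi$ and homogeneous of degree $1$ and $0$. The symbol $f$ is real,
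\begin{equation}\label{sign}
f(x,t,y,\zeta)>0,\quad t'\ge t\quad\Longrightarrow\quad f(x',t',y,\zeta)\ge0\quad\text{for all }x',
\end{equation}
and each $c=c_k$ satisfies
\begin{equation}\label{sub}
|c|^4\le C\big(|f|+|\partial_{z,\zeta}f|^2\big)\qquad\text{when }|\zeta|=1.
\end{equation}
\end{prop}

\begin{proof}
By the homogeneous Darboux theorem \cite[Sections 21.1--21.2]{Ho} we may arrange that $\st=\{\xi=0\}$. Then $\re p_s|_{\st}$ is a function of $(z,\zeta)$, which a canonical transformation in these variables turns into $\tau$. We conjugate with a microlocally unitary Fourier integral operator. Apart from the change of variables, this alters $\re p_s$ by $H_p\phi$ and $\im p_0$ by $H_{\im p_s}\phi$, with $\phi$ real of degree $0$. So the hypotheses are preserved.

Put $f=-q$, $c_0=-i\im p_0|_{\xi=0}$ and $c_k=-i\partial_{\xi_k}\im p_s|_{\xi=0}$ for $k\ge1$, and expand the symbol of $P^*$ by Taylor's formula in $\xi$. With $\xi_0=1$, the Weyl symbols of $\sum D_ja_{jk}^wD_k$ and $c_k^wD_k$ differ from $\sum a_{jk}\xi_j\xi_k$ and $c_k\xi_k$ by real terms in $S^0$. We compensate for these in $a_{00}$ and obtain \eqref{nf}. Definition~\ref{subdef}(3) gives \eqref{sign}. Since $f$ has constant sign in $x$, Glaeser's inequality gives $|\partial_xf|^2\le C|f|$ when $|\zeta|=1$. Hence \eqref{H} implies \eqref{sub}.
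\end{proof}

\section{The microlocal estimate}\label{micro}

From now on $P^*$ is given by \eqref{nf}--\eqref{sub}, and we allow $d=0$. Let $\Gamma$ be a small conic neighborhood of $w_0$ in which $|\xi|<|\zeta|/8$. Let $\Gamma_T\subset\Gamma$ be the subset where
\[
|t|+|x|<T/2,\qquad|\xi|<T|\zeta|,\qquad|\ba-\ba(w_0)|<T.
\]
When $d=0$, only $t$ is restricted.

\begin{prop}\label{microest}
Let $s\in\br$, and let $c(x,z,\zeta)$ be homogeneous of degree $0$ and satisfy \eqref{sub}. There is a constant $C$ such that the following holds for all small $T$. Assume that $\varphi\in S^0$ is supported in $\Gamma_T$ and that $P^*\varphi^w=G+c^wG'$ modulo smoothing operators, where $G$ and $G'$ are pseudodifferential operators with wave front sets in $\Gamma$. Then for every $N$ there is a constant $C'$ such that
\begin{equation}\label{me}
\mn{\bD\varphi^wu}_{(s)}^2\le CT\big(\mn{Gu}_{(s+1/4)}^2+\mn{G'u}_{(s)}^2\big)+C'\mn u_{(-N)}^2,\qquad u\in C_0^\infty.
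\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\varphi=1$ in a conic neighborhood of $w_0$. For (a), let $G=P^*\varphi^w$ and $G'=0$. Then \eqref{me} gives \eqref{loss}, since $w_0$ is outside the wave front sets of $[P^*,\varphi^w]$ and $1-\varphi^w$. In case (b), $c=1$ satisfies \eqref{sub} near $w_0$, so we may take $G=0$ and $G'=P^*\varphi^w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pt}]
The standard reduction \cite[Theorems 21.3.6 and 26.4.12]{Ho} gives $P^*=D_t+if^w+p_0^w$, where $f(t,y,\eta)$ satisfies \eqref{sign} and $p_0\in S^0$. Conjugation with $(e^\phi)^w$, where $\phi$ is real and $\partial_t\phi=\im p_0$, makes $p_0$ real modulo $S^{-1}$. This is \eqref{nf} with $d=0$ and $c_0=0$, and the first statement follows as above.

For the second statement, take a characteristic point over $x_0$ and a linear coordinate $t$, vanishing at $x_0$, with $\partial_\tau p\ne0$ there. Malgrange's theorem writes $\bar p$ as an elliptic factor times $\tau+a+ib$, with $a$, $b$ real and independent of $\tau$. The flow of $\tau+a$ then gives the reduction by a canonical transformation which preserves $t$.

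Take $\varphi=\varphi_0(t/T)\varphi_1(y,\zeta)$, where $\varphi_1$ is a fixed conic cutoff and $\varphi_0=1$ on $[-1/4,1/4]$. The commutator $[D_t,\varphi^w]$ is smoothing on functions concentrated in $|t|\le T/8$. Modulo $\Psi^{-1}$, the rest of $[P^*,\varphi^w]$ is $c^wG'$, where $c=\{f,\varphi_1\}$ satisfies \eqref{sub} and $G'$ is a cutoff with symbol bounded by $1$. We add the estimates \eqref{me} for finitely many points and an elliptic estimate. For $u$ supported close to $x_0$ this gives
\[
\mn u^2_{(s)}\le C\mn{P^*u}^2_{(s-m+5/4)}+CT\mn u^2_{(s)}+C_T\mn u^2_{(s-3/4)},
\]
with $C$ independent of $T$. It remains to take $T$ small and interpolate.
\end{proof}

We now localize in frequency. Let $h$ run through the negative powers of $2$, and put $\Xi=h^{1/2}\xi$, or $h^{1/2}D_x$ as an operator. Take dyadic partitions $\sum_h\psi_0(h\zeta)^2=1$ for large $\zeta$, and $\sum_R\psi_R(\Xi)^2=1$ with $R=1,2,4,\dots$. Here $\psi_0$ is supported in $1/2\le|\zeta|\le2$, $\psi_R$ in $R/2\le|\Xi|\le2R$ for $R\ge2$, and $\psi_1$ in $|\Xi|\le2$. Put
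\[
\psi=\psi_0(hD_z)\psi_R(\Xi),\qquad v=\psi\varphi^wu,\qquad1\le R\le h^{-1/2}.
\]
Larger $R$ contribute only smoothing terms, and when $d=0$ we have $R=1$.

A term is \emph{negligible} if for each $N$ it is bounded by $C'h^N\mn u_{(-N)}$, or by the square of this, where $C'$ may depend on $T$. We write $a\preceq b$ if $a\le Cb$ modulo negligible terms for $h\le h_0(T)$, with $C$ independent of $T$, $h$ and $R$.

We multiply the symbols in \eqref{nf}, and $c$, by nonnegative cutoffs equal to $1$ near $\overline\Gamma\cap\{1/4\le h|\zeta|\le4\}$. The cutoffs for $f$, $c_k$ and $c$ are independent of $\xi$, and the one for $f$ equals $1$ on the supports of the others. This causes only negligible errors. Now \eqref{sign} holds globally, and $a_{jk}$, $hf$, $c_k$, $c$, $r_{jk}/h$ are bounded in $S(1,g)$, where $g=dx^2+dz^2+h^2(d\xi^2+d\zeta^2)$. Put
\[
A=\sum D_ja_{jk}^wD_k,\qquad F=f^w,\qquad L=D_t+A+iF.
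\]
We use the symplectic coordinates $X=(h^{-1/2}z,h^{1/2}\zeta)$, so $t=h^{1/2}X_1$. Primes on $f$ denote derivatives in $X$. Then
\begin{equation}\label{fb}
|\partial_x^\beta f^{(k)}|\le C_{\beta k}h^{k/2-1},\qquad\text{and we put}\qquad\Phi=1+|f|+|f'|.
\end{equation}
A symbol $c$ is \emph{admissible} if it is bounded in $S(1,g)$, is independent of $\xi$, and satisfies $|c|^2\le Ch^{1/2}\Phi$. Condition \eqref{sub} becomes $|c|^2\le Ch^{1/2}(|f|^{1/2}+|f'|)$, so it implies admissibility.

\begin{prop}\label{semi}
For small $T$ there are symmetric operators $\cM$, depending on $h$, $R$ and $T$, such that for every admissible $c$
\begin{gather}
\mn{\cM v}^2+h^{-1/2}\mn{c^w\cM v}^2+T^{-1}h^{1/2}\mn{\bD v}^2\preceq\im(Lv,\cM v),\label{s1}\\
\mn{\bD\cM v}\preceq R\mn{\bD v}.\label{s2}
\end{gather}
\end{prop}

\begin{proof}[Proof that Proposition~\ref{semi} implies Proposition~\ref{microest}]
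Let $\tilde\psi$ be slightly larger cutoffs with bounded overlap. We claim that, modulo negligible terms,
\begin{equation}\label{dec}
Lv=\psi Gu+\sum_l\tilde c_l^{\,w}g_l+h^{1/2}R^{-1}\sum_jD_jg_j',
\end{equation}
with a fixed number of admissible $\tilde c_l$ and with
\[
\mn{g_l}+\mn{g_j'}\preceq K:=\mn{\bD\tilde\psi\varphi^wu}+\mn{\tilde\psi G'u}.
\]
In fact, $\psi$ commutes with $D_t$ and $D_j$. The operators $r_{jk}^w$, and the commutators of $\psi$ with $a_{jk}^w$, $c_k^w$ and $c^w$, have norm $O(h^{1/2}/R)$. So they contribute to the last sum, while $c_k^w$ and $c^w$ contribute to the middle one. Next, $[\psi_0(hD_z),F]=\tilde c^{\,w}+O(h)$ with $|\tilde c|\le Ch^{1/2}|f'|$, and $\tilde c$ is admissible since $|f'|\le Ch^{-1/2}$. Finally, $[\psi_R(\Xi),F]$ has norm $O(h^{-1/2}/R)$ and is localized where $|\Xi|\sim R$, also for $R=1$. Factoring out $\Xi_j/R$ on both sides puts it in the last sum. This proves \eqref{dec}.

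Inserting \eqref{dec} in \eqref{s1}, and using \eqref{s2} and the Cauchy--Schwarz inequality, we get
\[
\mn{\bD v}^2\preceq T\big(h^{-1/2}\mn{\psi Gu}^2+K^2\big).
\]
Multiply by $h^{-2s}$ and sum over $h$ and $R$. For small $T$ the resulting term $CT\mn{\bD\varphi^wu}^2_{(s)}$ is absorbed on the left, which gives \eqref{me}.
\end{proof}

\section{The weight function}\label{weight}

Constants in this section and the next two depend only on the bounds in \eqref{fb}. We write $\w s=1+|s|$, and $e_1$ is the unit vector in the $X_1$ direction. Let
\[
\cO=\{X:\ f(x,X-se_1)>0\text{ for some }x\text{ and some }s\ge0\}.
\]
Let $\delta$ be the function $\operatorname{dist}(X,\complement\cO)-\operatorname{dist}(X,\cO)$, truncated at $\pm h^{-1/2}$. It is independent of $x$, nondecreasing in $t$, and Lipschitz with constant $1$. By \eqref{sign} we have $f\ge0$ on $\overline\cO$ and $f\le0$ outside $\cO$, for all $x$. Thus $\delta f\ge0$, and $f=0$ on $\partial\cO$.

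Put $\alpha=\sup_x|f'|$, which is Lipschitz and at most $Ch^{-1/2}$. We use Taylor's formula at a nearest point of $\partial\cO$, or \eqref{fb} if $|\delta|=h^{-1/2}$, to obtain
\begin{equation}\label{Phib}
\Phi\le C\dl(\dl+\alpha)\le C'h^{-1/2}\dl.
\end{equation}
The function
\[
\mu_0=\frac{\dl^2}{8(\dl+\alpha)}
\]
is Lipschitz. It satisfies $h^{1/2}\dl^2/C\le\mu_0\le\dl/8$ and $\mu_0(X+Y)\le C\mu_0(X)\w Y^3$.

\begin{lem}\label{flat0}
For each $X$ there is a unit vector $e$ such that
\[
|\delta(X+Y)-\delta(X)-e\cdot Y|\le C\mu_0(X)\w Y^2\qquad\text{for all }Y.
\]
\end{lem}

\begin{proof}
Choose $x$ with $|f'(x,X)|\ge\alpha(X)/2$, and let $e$ be the direction of $f'(x,X)$, or any unit vector if $\alpha(X)=0$. Put $\rho=\w{\delta(X)}+|Y|$. It suffices to bound the left side by $C\rho^2/(\dl+\alpha)$, evaluated at $X$. If $\rho\ge c\alpha$ for a fixed small $c>0$, this follows from the Lipschitz bound.

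Otherwise $\rho<h^{-1/2}$, so $\delta$ is not truncated at $X$ or at $X+Y$. Let $\ell$ be the first order Taylor polynomial of $f(x,\cdot)/|f'(x,X)|$ at $X$. Its error is at most $C\rho^2/\alpha$ within distance $2\rho$ of $X$. Let $Z$ be $X$ or $X+Y$. There is a point $Z'\in\overline\cO$ with
\[
|Z'-Z|=|\delta(Z)|,\qquad\ell(Z')\le\ell(Z)-\delta(Z).
\]
Indeed, take $Z'=Z-\delta(Z)e$ if $\delta(Z)\ge0$, and a nearest point of $\overline\cO$ otherwise. Since $f(x,Z')\ge0$, we get $\delta(Z)\le\ell(Z)+C\rho^2/\alpha$. The same argument with $\complement\cO$ gives $\delta(Z)\ge\ell(Z)-C\rho^2/\alpha$. Subtracting the results for the two points proves the lemma.
\end{proof}

The weight is defined by
\begin{equation}\label{mudef}
\mu(X)=\inf\big\{\delta(X_+)-\delta(X_-)+\mu_0(X_+)+\mu_0(X_-)\big\},
\end{equation}
where the infimum is over $X_\pm=X\pm s_\pm e_1$ with $s_\pm\ge0$. It is independent of $x$. It is Lipschitz, being an infimum of uniformly Lipschitz functions.

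\begin{prop}
We have $\mu(X+Y)\le C\mu(X)\w Y^3$ and
\begin{equation}\label{mub}
h^{1/2}\dl^2/C\le\mu\le\dl/4,\qquad\mu|f'|\le\dl^2,\qquad\mu\Phi\le C\dl^3.
\end{equation}
For each $X$ there is a unit vector $e$ such that
\begin{equation}\label{flat}
|\delta(X+Y)-\delta(X)-e\cdot Y|\le C\mu(X)\w Y^2\qquad\text{for all }Y.
\end{equation}
\end{prop}

\begin{proof}
The upper bounds in \eqref{mub} follow from $\mu\le2\mu_0$ and \eqref{Phib}. Choose $X_\pm$ so that the expression in \eqref{mudef} is at most $3\mu(X)/2$. Then $\w{\delta(X_\pm)}\ge5\w{\delta(X)}/8$, which gives the lower bound. Let $e_\pm$ be the vectors of Lemma~\ref{flat0} at $X_\pm$. By monotonicity,
\[
\delta(X_-+Y)\le\delta(X+Y)\le\delta(X_++Y).
\]
Hence $(e_--e_+)\cdot Y\le C\mu(X)\w Y^2$, and taking $|Y|=1$ gives $|e_+-e_-|\le C\mu(X)$. It follows that $\delta(X_++Y)-\delta(X_-+Y)\le C\mu(X)\w Y^2$. This gives \eqref{flat} with $e=e_-$. Using the points $X_\pm+Y$ in \eqref{mudef} gives the bound for $\mu(X+Y)$.
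\end{proof}

The next construction is due to H\"ormander, see \cite{Le06,De24}.

\begin{prop}\label{beta}
For each $T>0$ there is a Lipschitz function $\beta(X)$ with $|\beta-\delta|\le\mu$ and $\partial_t\beta\ge(2T)^{-1}\mu\,1_{|t|<T}$ almost everywhere.
\end{prop}

\begin{proof}
Fix all variables except $t$. If $s\le r\le t$, then \eqref{mudef} gives
\[
\mu(r)\le\delta(t)-\delta(s)+\mu(s)+\mu(t).
\]
To see this, use a nearly optimal $X_-$ for $s$ and a nearly optimal $X_+$ for $t$. Now put
\[
\beta(t)=\sup_{s\le t}\Big(\delta(s)-\mu(s)+\frac1{2T}\int_s^t\mu(r)1_{|r|<T}\,dr\Big).
\]
The inequality above gives $\beta\le\delta+\mu$, and the choice $s=t$ gives $\beta\ge\delta-\mu$. The bound on $\partial_t\beta$ is immediate. For fixed $t-s$, the expression is Lipschitz in $X$, uniformly in $t-s$. So $\beta$ is Lipschitz.
\end{proof}

\section{Properties of the symbol}

We show that near each point $f$ is close to a nonnegative multiple of $\delta$. Put
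\[
\lambda=\frac{|f|+|f'|}{\dl},\qquad\Theta=\frac\Phi{\dl^2},\qquad r^2=\Phi\min\big(1+\Theta,\ \mu\dl^6\big).
\]

\begin{prop}\label{div}
Suppressing the parameter $x$, we have for all $X$ and $Y$
\begin{equation}\label{dive}
|f(X+Y)-\lambda(X)\delta(X+Y)|+|f''(X+Y)|+h^{1/2}\le Cr(X)\w Y^3.
\end{equation}
\end{prop}

\begin{proof}
Functions written without argument are evaluated at $X$. Since $|f|-\lambda|\delta|=\lambda-|f'|$, the left side is at most $C(|f'|+\lambda+1)\w Y^2$. If $|\delta|\le1$, then $|f'|\le2\lambda$. Otherwise $f$ has constant sign within distance $|\delta|$ of $X$, so $|f'|\le|f|/\rho+C\rho$ for $0<\rho\le|\delta|$. Taking $\rho=\min(|\delta|,\Phi^{1/2})$, we get in both cases
\[
|f'|+\lambda+1\le C\Phi^{1/2}(1+\Theta)^{1/2}.
\]
If $\mu\dl\ge c_0$ for a fixed $c_0>0$, then $1+\Theta\le C\mu\dl^3$ by \eqref{mub}, and we are done.

So assume that $\mu\dl<c_0$ with $c_0$ small, and put $r_0=(\mu\Phi)^{1/2}$. We must prove \eqref{dive} with $\dl^3r_0$ in place of $r$. By \eqref{mub},
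\begin{equation}\label{r0}
\mu|f'|\le\dl r_0,\qquad\mu\lambda\le C\dl r_0,\qquad h^{1/2}\le C\mu\le Cr_0.
\end{equation}

We first estimate $f''$. Let $\rho=\min(c_1,\dl r_0)/\mu$, with $c_1$ small and $c_0\ll c_1$. Then $8\dl\le\rho\le c_1/\mu$. If $|Y|\le\rho$ and $e\cdot Y\ge\rho/2$, then \eqref{flat} gives $f(X+Y)\ge0\ge f(X-Y)$. Hence $|f(X+Y)+f(X-Y)|\le f(X+Y)-f(X-Y)$, and Taylor's formula gives
\[
|2f+f''(Y,Y)|\le2|f'|\rho+Ch^{1/2}\rho^3.
\]
These $Y$ include a ball of radius $\rho/4$. Taking second differences, we obtain
\begin{equation}\label{f2}
|f''|\le C\big(|f'|/\rho+h^{1/2}\rho\big)\le C'\dl r_0.
\end{equation}

Next let $f_1(Y)=f+f'\cdot Y$ and $\ell(Y)=\delta+e\cdot Y$. For $|Y|\le3\dl$, \eqref{f2} and \eqref{flat} give
\[
|f(X+Y)-f_1(Y)|\le C\dl^3r_0,\qquad|\delta(X+Y)-\ell(Y)|\le\varepsilon:=C\mu\dl^2\le\dl.
\]
If $\ell(Y)=0$ and $|Y|\le\dl$, then $\pm f(X+Y\pm\varepsilon e)\ge0$. Hence $|f_1(Y)|\le C\dl^3r_0$ by \eqref{r0}. These $Y$ include a unit disc in the hyperplane $\ell=0$. Therefore
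\[
f_1=\lambda_1\ell+f_2,\qquad\lambda_1=f'\cdot e,\qquad|f_2(0)|+|f_2'|\le C\dl^3r_0,
\]
where $f_2$ is affine and constant in the direction $e$.

At $Y=(\dl-\delta)e$ we have $\ell(Y)=\dl$ and $f(X+Y)\ge0$, so $\lambda_1\ge-C\dl^2r_0$. Also
\[
\lambda\dl=|f_1(0)|+|f_1'|=|\lambda_1|\dl+O(\dl^3r_0).
\]
Thus $|\lambda-\lambda_1|\le C\dl^2r_0$, and $|f_1-\lambda\ell|\le C\dl^3r_0\w Y$ for all $Y$. Now \eqref{dive} follows from \eqref{flat}, \eqref{r0}, \eqref{f2} and $|f'''|\le Ch^{1/2}$.
\end{proof}

\section{The Wick quantization}

Here $x$ is fixed and $u\in\mathcal S(\br^{n'})$, where $n'=n-d$. Let $U_X$ be the unitary phase space translations, and $\phi_X=U_X\phi_0$ the translates of the normalized standard Gaussian. Then $\cT u(X)=(2\pi)^{-n'/2}(u,\phi_X)$ is an isometry into $L^2(\br^{2n'})$. The Wick quantization is
\[
a^\wick=\cT^*a\cT=(\mathsf G*a)^w,\qquad\mathsf G(X)=\pi^{-n'}e^{-|X|^2},
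\]
see \cite[Appendix]{Le06}. We put
\[
B=\delta^\wick,\qquad\mn u_\nu^2=\int\nu|\cT u|^2\,dX\quad\text{for }\nu\ge0.
\]

A positive function $\nu$ is \emph{temperate} if $\nu(X+Y)\le C\nu(X)\w Y^N$, uniformly in the parameters. The functions $\dl$, $\mu$ and $\Phi$ are temperate. So are sums, products, real powers and minima of temperate functions.

Let $\nu$ be temperate. A family of operators $S_X$, possibly constant in $X$, has \emph{size $\nu$} if the operators $\nu(X)^{-1}U_X^*S_XU_X$ are equicontinuous on $\mathcal S$. Sizes multiply under composition. The family $a_X^w$ has size $\nu$ if all derivatives of $a_X$ are $O(\nu(X)\w Y^N)$ at $X+Y$. For $a_X^\wick$ it suffices that $a_X$ itself satisfies this bound.

If $S_X$ has size $\nu$, then $|(S_X\phi_X,\phi_{X+Y})|\le C_N\nu(X)\w Y^{-N}$ for every $N$. By Schur's lemma, for every temperate $\nu_0$,
\begin{equation}\label{schur}
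\int\nu_0|(u,S_X\phi_X)|^2\,dX\le C\mn u^2_{\nu_0\nu^2},\qquad\mn{Su}_{\nu_0}\le C\mn u_{\nu_0\nu^2},
\end{equation}
the second inequality being for a single operator $S$ of size $\nu$.

We have $F=f^\wick+(f-\mathsf G*f)^w$, and all derivatives of $f-\mathsf G*f$ at $X+Y$ are $O(|f''(X)|+h^{1/2}\w Y)$. So Proposition~\ref{div} shows that
\begin{equation}\label{FB}
F-\lambda(X)B\quad\text{has size }r.
\end{equation}

\begin{lem}\label{ell}
Let $\nu$ be temperate. For all sufficiently large $\rho$, with $C$ independent of $\rho$,
\[
\mn u^2_\nu\le C\mn{Bu}^2_{\nu(\rho+|\delta|)^{-2}}+C\mn u^2_{\nu1_{|\delta|<\rho}}.
\]
\end{lem}

\begin{proof}
The weight $\nu'=\nu(\rho+|\delta|)^{-2}$ is temperate uniformly in $\rho\ge1$, and $B-\delta(X)$ has size $1$. By \eqref{schur},
\[
\mn u^2_{\nu'\delta^2}\le2\mn{Bu}^2_{\nu'}+C_0\mn u^2_{\nu'}.
\]
If $\rho^2\ge2C_0$, then $\nu'(\delta^2-C_0)$ is at least $\nu/8$ where $|\delta|\ge\rho$, and at least $-\nu/2$ elsewhere.
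\end{proof}

For a function $\omega$ on $\br$, put $J\omega(s)=s\omega(s)-\frac12\omega'(s)$.

\begin{lem}\label{Jlem}
Let $\omega$ be a symbol of order $-k$ on $\br$, where $k=1$ or $2$. Then both $\omega(\delta)^\wick B$ and $B\,\omega(\delta)^\wick$ differ from $(J\omega)(\delta)^\wick$ by operators of size $\min(\dl^{-k},\mu\dl)$.
\end{lem}

\begin{proof}
We have $B=\delta(X)$ modulo size $1$, and $\omega(\delta)^\wick=\omega(\delta(X))$ modulo size $\dl^{-k-1}$. So all three operators equal $\delta(X)\omega(\delta(X))$ modulo size $\dl^{-k}$. This is the first bound.

For the second, let $\ell$ be the affine function which approximates $\delta$ at $X$ in \eqref{flat}. The functions $\omega$ and $J\omega$ are bounded and Lipschitz, and $B$ has size $\dl$. So replacing $\delta$ by $\ell$ changes each of the three operators by size $\mu\dl$. After this replacement they are equal. Indeed, since $|\ell'|=1$, we have $\omega(\ell)^\wick=(\mathsf G_1*\omega)(\ell)^w$ with $\mathsf G_1(s)=\pi^{-1/2}e^{-s^2}$. Composition with $\ell^\wick=\ell^w$, on either side, multiplies this Weyl symbol by $\ell$. Finally $s\,(\mathsf G_1*\omega)=\mathsf G_1*J\omega$, because $s\mathsf G_1=-\mathsf G_1'/2$.
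\end{proof}

\section{The multiplier estimate}\label{mult}

Define
\[
\omega_0=(2+s^2)^{-1/2},\quad\omega_2=(2+s^2)^{-1},\quad\omega_1=J\omega_2,\quad\chi_0=J\omega_0,\quad\chi_1=J\omega_1.
\]
Then $\chi_0'=(5+s^2)(2+s^2)^{-5/2}$. The function $\chi_1$ is even, bounded and rational, so $\chi_1'=O(\w s^{-3})$. Hence there are $\sigma_0,c>0$ such that
\begin{equation}\label{pos}
\chi_0'+\sigma\chi_1'\ge c\w s^{-3},\qquad\omega_0+\sigma\omega_1\ge c\w s^{-1}\qquad\text{for }|\sigma|\le\sigma_0.
\end{equation}
Let $\gamma\ge1$ and $T\le\sigma_0/\gamma$, and put $\sigma=\gamma\max(-T,\min(t,T))$. With $\beta$ from Proposition~\ref{beta}, the multiplier is
\[
M=\big(\chi_0(\beta)+\sigma\chi_1(\beta)\big)^\wick.
\]
It is symmetric, uniformly bounded and independent of $x$. Put $\kappa=\mu\dl^{-3}$ and
\[
\cG(u)=\mn{Bu}_\Theta^2+T^{-1}\mn u_\kappa^2.
\]

\begin{prop}\label{core}
One can fix $\gamma$ so that for small $T$, $h^{1/2}\le T$ and every $x$,
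\begin{gather}
\cG(u)\le C\im\big((D_t+iF)u,Mu\big)+C_T\mn u^2_{1_{|t|\ge T}},\label{c1}\\
\mn{Mu}_\Phi^2+\mn{Fu}_{1/\Phi}^2+T^{-1}h^{1/2}\mn u^2\le C\cG(u).\label{c2}
\end{gather}
\end{prop}

\begin{proof}
In this proof, constants depend on $\gamma$, $T$ and $\varepsilon$ only as indicated. Put
\[
U=\mn{Bu}_\Theta,\qquad V=\mn{Bu}_{\dl^{-2}}\le U,\qquad W=\mn u_\kappa,
\]
and
\[
\nu_1=\min(\Theta,\mu\dl^6),\qquad\nu_2=\min(1,\mu\dl^6),\qquad\nu_3=\min(\dl^{-1},\mu\dl^2).
\]
On $|\delta|<\rho$ these weights are at most $C_\rho\kappa$. So for every $\varepsilon>0$, Lemma~\ref{ell} gives
\begin{equation}\label{abs}
\mn u_{\nu_1}\le\varepsilon U+C_\varepsilon W,\qquad\mn u_{\nu_2}\le C(V+W),\qquad\mn u_{\nu_3}\le\varepsilon V+C_\varepsilon W.
\end{equation}
In the same way, $h^{1/2}\mn u^2\le C(h^{1/2}V^2+W^2)$.

\emph{Factorization.} Let $E=\cT Fu-\lambda\cT Bu$. By \eqref{FB}, \eqref{schur} and \eqref{abs},
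\begin{equation}\label{E}
\Big(\int|E|^2\Phi^{-1}dX\Big)^{1/2}\le C\mn u_{\nu_1+\nu_2}\le\varepsilon U+CV+C_\varepsilon W.
\end{equation}
Since $\lambda^2/\Phi\le\Theta$, this gives $\mn{Fu}_{1/\Phi}\le C(U+W)$.

Next let $\omega=\omega_0(\delta)+\sigma\omega_1(\delta)$, which is comparable to $\dl^{-1}$, and put $S=M-\omega^\wick B$. Since $|\beta-\delta|\le\mu\le\dl/4$, we have $\chi_j(\beta)-\chi_j(\delta)=O(\kappa)$. Replacing $\sigma$ by the constant $\sigma(X)$ changes $S$ by size $\gamma h^{1/2}$. By Lemma~\ref{Jlem} and \eqref{mub}, $S$ therefore has size $\gamma\min(\dl^{-1},\mu\dl)$. As $\mu\Phi\le C\dl^3$, we obtain
\begin{equation}\label{S}
\mn{Su}_\Phi\le C\gamma\mn u_{\nu_1}\le\varepsilon U+C_{\varepsilon,\gamma}W.
\end{equation}
Also $\mn{\omega^\wick Bu}_\Phi\le CU$ by \eqref{schur}. This proves \eqref{c2} for any fixed $\gamma$.

\emph{The term with $F$.} We have the identity
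\[
\re(Fu,Mu)=\int\omega\lambda|\cT Bu|^2\,dX+\re\int\omega E\,\overline{\cT Bu}\,dX+\re(Fu,Su).
\]
By \eqref{pos}, $\omega\lambda\ge c(\Theta-\dl^{-2})$, so the first term is at least $c(U^2-V^2)$. The second is bounded by $CU$ times the left side of \eqref{E}. The third is bounded by $\mn{Fu}_{1/\Phi}\mn{Su}_\Phi$. Fixing $\varepsilon$ small, we get
\begin{equation}\label{Fl}
\re(Fu,Mu)\ge cU^2/2-CV^2-C_\gamma W^2.
\end{equation}

\emph{The time derivative.} By Proposition~\ref{beta} and \eqref{pos},
\[
\partial_t\big(\chi_0(\beta)+\sigma\chi_1(\beta)\big)\ge1_{|t|<T}\big(\gamma\chi_1(\delta)+(c'/T-C\gamma)\kappa\big)
\]
with $c'>0$. Two applications of Lemma~\ref{Jlem} show that $\chi_1(\delta)^\wick-B\,\omega_2(\delta)^\wick B$ has size $\nu_3$. By \eqref{schur} and \eqref{abs},
\[
(\chi_1(\delta)^\wick u,u)\ge V^2/2-C\mn u^2_{\nu_3}\ge V^2/4-CW^2.
\]
Consequently
\begin{equation}\label{tl}
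2\im(D_tu,Mu)\ge\gamma V^2/4+(c'/T-C\gamma)W^2-C_T\mn u^2_{1_{|t|\ge T}}.
\end{equation}
The coefficient of $V^2$ in \eqref{Fl} is independent of $\gamma$. So we first choose $\gamma$ large and then $T$ small, and \eqref{Fl} and \eqref{tl} give \eqref{c1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{semi}]
Weighted norms and $\cG$ are now integrated over $x$. Let $M_1=M$. For $R\ge2$, let $M_R=\delta_R^\wick$, where $\delta_R$ is $\delta$ truncated at $\pm R$. Take $\phi\in C_0^\infty(\br^d)$ real and equal to $1$ on the unit ball, and put
\[
b(x)=\phi(x/T)\ba(w_0)^{-1}x,\qquad\Lambda_0=(b\cdot\xi)^w,\qquad\Lambda=\epsilon T^{-1}h^{1/2}\Lambda_0,\qquad\cM=M_R+\Lambda.
\]
Here $0<\epsilon\le1$ will be chosen before $T$. When $d=0$ we put $\Lambda=0$.

\emph{The term with $A$.} The Weyl symbol of $M_R$ is independent of $(x,\xi)$, and its derivatives of positive order are uniformly bounded. In the variables $(h^{-1/2}x,\Xi,X)$, the derivatives of $a_{jk}$ of positive order are $O(h^{1/2})$. Hence $\mn{[a_{jk}^w,M_R]}\le Ch^{1/2}$, and
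\[
|\im(Av,M_Rv)|\le Ch^{1/2}\mn{\bD v}^2.
\]
If $d=0$, this estimate and Proposition~\ref{core} give \eqref{s1} and \eqref{s2}. Here we use that $\mn v_{1_{|t|\ge T}}$ is negligible, and that an admissible $c^w$ has size $h^{1/4}\Phi^{1/2}$, so that
\begin{equation}\label{cM}
h^{-1/2}\mn{c^wMv}^2\le C\mn{Mv}_\Phi^2.
\end{equation}

Assume now that $d\ge1$. Since $v$ is concentrated in $|x|\le T/2$, Poincar\'e's inequality gives $\mn v\preceq T\mn{D_xv}$. Also $b$ is linear there, and $|b|\le CT$. For $h^{1/2}\le T$ it follows that
\begin{equation}\label{Lam}
\mn{\Lambda v}\preceq h^{1/2}\mn{\bD v},\qquad\mn{\bD\Lambda v}\preceq R\mn{\bD v},
\end{equation}
which gives \eqref{s2}. We have
\[
(i[A,\Lambda_0]v,v)=2\re\sum\big(a_{jk}^wD_kv,\,i[D_j,\Lambda_0]v\big)+\sum\big(i[a_{jk}^w,\Lambda_0]D_kv,D_jv\big).
\]
On $\Gamma_T$ we have $i[D_j,\Lambda_0]=(\ba(w_0)^{-1}D_x)_j$ for $j\ge1$, $\ba=\ba(w_0)+O(T)$ and $\{a_{jk},b\cdot\xi\}=O(T)$. Modulo negligible terms, the right side is therefore at least $(2-CT)\mn{D_xv}^2\ge\mn{\bD v}^2$. Thus, modulo negligible terms,
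\begin{equation}\label{Al}
\im(Av,\cM v)\ge(\epsilon/2T-C)h^{1/2}\mn{\bD v}^2.
\end{equation}

\emph{The term with $F$ and $\Lambda$.} The operator $\Lambda$ commutes with $D_t$. The operator $F$ is symmetric and commutes with $\operatorname{div}b$, so the zero order part of $\Lambda$ does not contribute to $\re(Fv,\Lambda v)$. Hence
\begin{equation}\label{FL}
|\re(Fv,\Lambda v)|\le C\epsilon\mn{Fv}_{1/\Phi}\mn{\Xi v}_\Phi.
\end{equation}
Since $f$ has constant sign in $x$, \eqref{fb} and Glaeser's inequality show that $|f|^{1/2}$ is Lipschitz in $x$ with constant $Ch^{-1/2}$. The same is true of $|f'|$. Therefore
\[
\Phi(x',X)\le C\Phi(x,X)(1+|x-x'|^2/h).
\]
On functions with spectrum in $|\Xi|\le2R$, the operator $\Xi/R$ is a convolution in $x$ with a fixed Schwartz function, dilated to width $h^{1/2}/R$ with its $L^1$ norm preserved. Young's inequality gives
\begin{equation}\label{Bern}
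\mn{\Xi v}_\Phi\le CR\mn v_\Phi,\qquad\mn{\Xi Bv}_\Theta\le CR\mn{Bv}_\Theta.
\end{equation}

\emph{The case $R=1$.} Apply Lemma~\ref{ell} to $\Xi v$ with $\nu=\Phi$. By \eqref{Phib} and \eqref{Bern},
\[
\mn{\Xi v}^2_\Phi\le C\mn{B\Xi v}^2_\Theta+Ch^{-1/2}\mn{\Xi v}^2\le C'\big(\cG(v)+h^{1/2}\mn{\bD v}^2\big).
\]
By \eqref{c2}, the right side of \eqref{FL} is then at most $C\epsilon(\cG(v)+h^{1/2}\mn{\bD v}^2)$. We add \eqref{c1} and \eqref{Al}, and take first $\epsilon$ and then $T$ small. This gives
\[
\cG(v)+T^{-1}h^{1/2}\mn{\bD v}^2\preceq\im(Lv,\cM v).
\]
Now \eqref{s1} follows from \eqref{c2}, \eqref{cM} and \eqref{Lam}.

\emph{The case $R\ge2$.} Now $R\mn v\le2h^{1/2}\mn{D_xv}$. We have $\im(D_tv,M_Rv)\ge0$, since $\delta_R$ is nondecreasing in $t$. The family $F-f(x,X)$ has size $h^{-1/2}$, and \eqref{Phib} gives
\[
f\delta_R=|f|\min(|\delta|,R)\ge R\Phi-Ch^{-1/2}R^2.
\]
Hence
\[
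\re(Fv,M_Rv)\ge R\mn v_\Phi^2-Ch^{-1/2}R^2\mn v^2\ge R\mn v^2_\Phi-C'h^{1/2}\mn{\bD v}^2.
\]
Since $F$ has size $\Phi$, \eqref{Bern} bounds the right side of \eqref{FL} by $C\epsilon R\mn v^2_\Phi$. With \eqref{Al}, and $\epsilon$ and $T$ small, we obtain $T^{-1}h^{1/2}\mn{\bD v}^2\preceq\im(Lv,\cM v)$. This implies \eqref{s1}, because here $\mn{\cM v}\preceq h^{1/2}\mn{\bD v}$.
\end{proof}

\appendix

\section{A nonsolvable operator}

We prove Theorem~\ref{counter}. For \eqref{ex} we have $p=|\xi|^2$ and $\st=\{\xi=0\}$. On $\st$ we have $\re p_s=\tau$, and $q=V(x)\eta\ge0$ near $w_0$. So $\subr$ holds.

The idea is that $V(x)\eta$ acts as a reflecting wall around the annuli where $V=0$. It traps waves with angular momentum $k\gg\log\eta$, and on these the last term of \eqref{ex} produces a Mizohata operator. Imaginary first order terms are a known obstruction in the Cauchy problem for Schr\"odinger type equations, see \cite{Ich}.

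Suppose that $P$ is microlocally solvable at $w_0$. By \cite[Lemma 26.4.5]{Ho} there are $N$, $s$ and a pseudodifferential operator $Q$ with $w_0\notin\wf(Q)$ such that
\begin{equation}\label{nec}
\mn u_{(-N)}\le C\big(\mn{P^*u}_{(s)}+\mn u_{(-N-4)}+\mn{Qu}\big)
\end{equation}
for $u\in C_0^\infty$ supported near the origin. Choose $0<\varepsilon<1$ so that \eqref{nec} applies in the box where $|t|,|x|,|y|\le\varepsilon$, and so that $\wf(Q)$ misses the direction $(\xi,\tau,\eta)=(0,0,1)$ over this box.

Fix an integer $j_0$ so large that the annulus
\[
\cA=\{(2j_0-1)\pi<1/|x|<2j_0\pi\}
\]
lies in $|x|<\varepsilon/2$. Then $V=0$ in $\cA$. Outside $\cA$, at a small distance $\rho$ from it, we have $V\ge\theta(c\rho)$. Fix also an open annulus $\mathcal B$ in $|x|<\varepsilon$ which surrounds $\cA$ and on which $V$ has a positive lower bound.

Let $\lambda$ be large and $k=\lceil\log^2\lambda\rceil$. In polar coordinates put $v_0=a(|x|)e^{ik\vartheta}$, where $a$ is fixed, $v_0\in C_0^\infty(\cA)$ and $\mn{v_0}=1$. For $\re\eta\ge0$ and $|t|\le1$ put
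\[
H=-\Delta_x-i\eta V,\qquad v_\eta(t)=e^{-i(t+1)H}v_0.
\]
The semigroup is contractive, holomorphic in $\eta$, and commutes with rotations. Since $H^jv_0=(-\Delta_x)^jv_0$, we have
\begin{equation}\label{Hj}
\mn{H^jv_\eta}\le C_jk^{2j}.
\end{equation}
Now let $\lambda\le\eta\le2\lambda$. Cauchy's inequalities give the first of the bounds
\begin{equation}\label{der}
\mn{\partial_\eta^jv_\eta}\le C_j\lambda^{-j},\qquad\mn{v_\eta}_{(2j)}\le C_j(\lambda+k^2)^j.
\end{equation}
The second follows by induction from \eqref{Hj} and $-\Delta_x=H+i\eta V$.

\emph{The wave remains in $\cA$.} Taking real and imaginary parts of $(Hv_\eta,v_\eta)$ gives
\[
\mn{\nabla v_\eta}^2+\lambda\int V|v_\eta|^2\,dx\le Ck^2.
\]
Let $\rho=c^{-1}\exp\big(-(\frac12\log\lambda)^{1/2}\big)$. Then $V\ge\lambda^{-1/2}$ at the points whose distance to $\cA$ is between $\rho$ and $2\rho$. Integrating radially from these points, we get
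\[
\mn{v_\eta}^2_{L^2(\partial\cA)}\le Ck^2\big(\rho+\rho^{-1}\lambda^{-1/2}\big)=O(k^{-\infty}).
\]
Let $\tilde v(t)$ solve $\partial_t\tilde v=i\Delta_x\tilde v$ in $\cA$, with Dirichlet boundary conditions and $\tilde v(-1)=v_0$. Then $\mn{\tilde v}=1$ and $\mn{\tilde v}_{H^2(\cA)}\le Ck^2$. By Green's formula,
\[
|\partial_t(v_\eta,\tilde v)_{L^2(\cA)}|\le Ck^2\mn{v_\eta}_{L^2(\partial\cA)}\to0\qquad\text{as }\lambda\to\infty.
\]
Hence $\mn{v_\eta(t)}_{L^2(\cA)}\ge1/2$ for $|t|\le1$ and large $\lambda$.

\emph{The wave is small in $\mathcal B$.} For real $\phi\in C_0^\infty(\mathcal B)$ and smooth $v$, the real and imaginary parts of $(Hv,\phi^2v)$ give
\[
\lambda\mn{\phi v}^2\le C\big(\mn{\phi Hv}^2+\mn{v\nabla\phi}^2\big).
\]
Apply this repeatedly to $v=H^jv_\eta$, with nested cutoffs, and use \eqref{Hj}. We find that $v_\eta=O(\lambda^{-\infty})$ in $L^2_{loc}(\mathcal B)$.

\emph{The approximate solution.} Take $0\ne g\in C_0^\infty(1,2)$ and put
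\[
U(x,t,y)=\lambda^{-1/2}e^{-kt^2/2}\int e^{iy\eta}g(\eta/\lambda)v_\eta(t,x)\,d\eta.
\]
Since $(x_1D_{x_2}-x_2D_{x_1})v_\eta=kv_\eta$ and $\partial_tv_\eta=-iHv_\eta$, we have $P^*U=0$. Let $u=\phi_1(x)\phi_2(t)\phi_3(y)U$, where the cutoffs are supported in the box and equal to $1$ near $0$. We choose $\phi_1=1$ on $\cA$, with $\nabla\phi_1$ supported in $\mathcal B$.

The function $U$ is $O(\lambda^{-\infty})$ in $L^2$ near the supports of the derivatives of the cutoffs. For $\phi_1$ this was just shown. For $\phi_2$ it follows from $k\ge\log^2\lambda$, and for $\phi_3$ from \eqref{der}. All derivatives of $U$ are polynomially bounded in $\lambda$, so interpolation gives $\mn{P^*u}_{(s)}=O(\lambda^{-\infty})$. The lower bound in $\cA$ and Plancherel's formula in $y$ give $\mn u\ge ck^{-1/4}$.

By \eqref{Hj} and \eqref{der}, the Fourier transform of $u$ is $O(\lambda^{-\infty})$, in every polynomially weighted $L^2$ norm, outside the set
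\[
|\xi|+|\tau|\le\lambda^{2/3},\qquad\lambda/2\le\eta\le3\lambda.
\]
Hence $\mn{Qu}=O(\lambda^{-\infty})$, and $\mn u_{(r)}$ is comparable to $\lambda^r\mn u$ for every $r$. This contradicts \eqref{nec} as $\lambda\to\infty$, and proves Theorem~\ref{counter}. \qed

\end{document}
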